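# Cuntz comparison and free independence in C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** An infinite-dimensional unital C\*-algebra with a faithful trace is shown to be selfless exactly when the trace determines the order of its Cuntz semigroup.

**1.** Coward, Elliott, and Ivanescu [5] described the order of the Cuntz semigroup as a relation between Hilbert modules: one module lies below another when each of its compactly contained submodules embeds in the other. They hoped that this order would produce isomorphisms, as well as rule them out. For separable, simple, non-elementary nuclear algebras it is now known to produce one: strict comparison implies $A\cong A\otimes\mathcal Z$. This was conjectured by Toms and Winter. It was proved in [17] for unital algebras with finitely many extremal traces, and in [18] in general (see also [8]).

Without nuclearity the implication fails. The algebra $C^*_r(\mathbb F_2)$ has strict comparison [2] and does not absorb $\mathcal Z$. Robert [21] introduced the free counterpart of absorption. An algebra $A\ne\mathbb C$ with a faithful trace is *selfless* if its diagonal embedding in some ultrapower extends to a trace-preserving embedding of the reduced free product $A*A$, with $A$ as the first factor. He proved that selflessness implies strict comparison.

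The converse is the non-nuclear counterpart of the Toms–Winter conjecture. Ozawa [19] obtained it for $\mathcal Z$-stable algebras, and also treated the purely infinite case (see also [10]). In the other cases known to me, such as the group algebras of [2] and [19], selflessness is derived from some additional structure, and comparison is deduced afterwards.

The converse is proved in Theorem 3 below, with no assumption of nuclearity, exactness, or separability. It rests on Theorem 2, which says that comparison turns freeness in trace into freeness in norm, even with amalgamation over a nuclear subalgebra. Applied to matrix algebras, this also proves the existence theorem of Haagerup and Thorbjørnsen [12] without random matrices (Corollary 5). Algebras with more than one trace are not treated, and no classification theorem is claimed.

Several ingredients come from earlier work. The use of the trace-kernel ideal follows [17], [15], and [23], and the first step in the proof of Theorem 1 is a form of the excision argument of [17]. Isometries which compress an algebra to a state were used to produce freeness in [25] and [19]. The first step in the proof of Theorem 2 is related to the universal property in [13]. Running a homotopy along a quasicentral approximate unit goes back to [27] (see also [16] and [26]). The new point is that comparison supplies such an isometry *commuting with the approximate unit*. One can then deform the part of the algebra that the trace does not see, and leave the rest alone.

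Throughout, algebras, subalgebras, and representations are unital, and a trace is a tracial state. Write $d_\tau(a)=\lim_k\tau(a^{1/k})$. Let us say that a trace $\tau$ on $A$ *determines comparison* if, for positive matrices $a,b$ over $A$,
$$d_\tau(a)<d_\tau(b)\quad\Longrightarrow\quad[a]\le[b]\ \text{ in }\operatorname{Cu}(A).$$

Fix a free ultrafilter $\omega$ on $\mathbb N$, and algebras $A_n$ with traces $\tau_n$ that determine comparison. Let $B$ be their norm ultraproduct and $\tau$ the limit trace. Put
$$J=\{x\in B:\tau(x^*x)=0\},\qquad \pi:B\to M=B/J.$$
Then $M$ is a tracial ultraproduct of finite factors (Appendix 6). We assume that $M$ is infinite-dimensional, so that it is a II$_1$ factor. Two standard facts will be used repeatedly (see Appendix 6 again).

(A) Consider countably many equations in finitely many bounded unknowns in $B$, each saying that a \*-polynomial with coefficients in $B$ has norm zero or trace zero. If every finite subset can be solved to any given accuracy, then all of them can be solved exactly.

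(B) For each separable subalgebra $S\subseteq B$ there is a positive contraction $h\in J\cap S'$ with $hx=x$ for all $x\in S\cap J$. In particular, $\|(1-h)y\|\le\|\pi(y)\|$ for $y\in S$. Call $h$ a *local unit* for $S$.

**Theorem.** *Let $E\subseteq B$ be a separable subalgebra, and let $\Phi:\pi(E)\to E$ be a nuclear unital completely positive map. There are a positive contraction $e\in J$, commuting with $E$, and a contraction $v\in B$, commuting with $e$, such that*
$$ex=x\quad(x\in E\cap J),\qquad v^*cv\,e=\Phi(\pi(c))\,e\quad(c\in E).$$

*Proof.* The proof has three steps. Comparison is used only in the first.

Let us show first that, for positive contractions $f,g\in J$, there is $w\in B$ with
$$gw=0,\qquad w^*cw=\tau(c)f\quad(c\in E).\tag{1}$$
By (A), it is enough to solve (1) approximately, for $c$ in a finite subset $F$ of the unit ball of $E$. Let $0<\epsilon<1$.

Since $M$ is simple and infinite-dimensional, its trace is a weak\* limit of pure states ([6], 11.2.4), and pure states can be excised [1]. So there is a positive element $q\in M$ of norm one with
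$$\|q(\pi(c)-\tau(c))q\|<\epsilon\qquad(c\in F).$$
Lift $q$ to a positive contraction $b_0$, choose a local unit $h$ for $C^*(E,b_0,g)$, and put $b=(1-h)b_0$. This is again a positive contraction lifting $q$, and by (B),
$$gb=0,\qquad\|b(c-\tau(c))b\|<\epsilon\quad(c\in F).$$

Represent $f$ and $b$ by sequences $(f_n)$ and $(b_n)$ of positive contractions, and put $b_n'=(b_n-1+\epsilon)_+$. The trace of $M$ is faithful, so
$$\lim_\omega d_{\tau_n}(b'_n)\ge\tau((q-1+\epsilon)_+)>0.$$
On the other hand, $d_{\tau_n}((f_n-\epsilon)_+)\le\tau_n(f_n)/\epsilon$, which tends to zero along $\omega$. Hence $[(f_n-\epsilon)_+]\le[b'_n]$ for all $n$ in some member of $\omega$. For these $n$ there is $w_n\in\overline{b'_nA_n}$ with $w_n^*w_n=(f_n-2\epsilon)_+$ (Appendix 6).

The resulting contraction $w\in B$ satisfies $\|w-bw\|\le\epsilon$ and $\|w^*w-f\|\le2\epsilon$. It follows that $\|gw\|\le\epsilon$. It also follows that $\|w^*(c-\tau(c))w\|\le5\epsilon$, and so $\|w^*cw-\tau(c)f\|\le7\epsilon$, for $c\in F$. This proves (1).

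Second, let us show that, if the positive contractions $f,g\in J$ commute with $E$, there is $w\in B$ with
$$gw=0,\qquad w^*cw=\Phi(\pi(c))f\quad(c\in E).\tag{2}$$
We begin by noting that $\Phi\circ\pi$ is a pointwise norm limit of maps of the form
$$\Phi'(c)=\sum_{m=1}^r\sum_{i,j=1}^k\tau(x_{mi}^*cx_{mj})\,y_{mi}^*y_{mj},\qquad x_{mi},y_{mi}\in E.$$
By nuclearity it suffices to check this for $\beta\circ\alpha\circ\pi$, where $\alpha:\pi(E)\to M_k$ and $\beta:M_k\to E$ are completely positive. The matrix $(\beta(e_{ij}))$ is positive, so $\beta(e_{ij})=\sum_sy_{si}^*y_{sj}$ with $y_{si}\in E$. The functional $(c_{ij})\mapsto\sum_{i,j}\alpha(c_{ij})_{ij}$ on $M_k(\pi(E))$ is positive. This algebra acts faithfully on $L^2(\pi(E),\tau)^k$, so the functional is a weak\* limit of sums of vector functionals, with vectors in $\pi(E)^k$. Thus $\alpha(\pi(c))_{ij}$ is approximated by sums $\sum_l\tau(x_{li}^*cx_{lj})$, as required.

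Given such a map $\Phi'$, choose $w_1,\dots,w_r$ successively, as follows. Let $h_m$ be a local unit for $C^*(E,g,w_1,\dots,w_{m-1})$, and use (1) to find $w_m$ with
$$h_mw_m=0,\qquad w_m^*cw_m=\tau(c)f\quad(c\in E).$$
Then $w_m\in J$ and $gw_m=0$. For $l<m$,
$$w_l^*cw_m=w_l^*h_mcw_m=w_l^*ch_mw_m=0.$$
Since $f$ and $g$ commute with $E$, the element $w=\sum_{m,i}x_{mi}w_my_{mi}$ satisfies $gw=0$ and $w^*cw=\Phi'(c)f$. Its norm is at most 2 once $\Phi'(1)$ is close to 1. So (2) follows from (A).

Finally, we construct $e$ and $v$. Fix an integer $N\ge1$. Put $f_{-1}=0$, and let $f_0$ be a local unit for $E$. Suppose that $f_j\in J\cap E'$ is a positive contraction with $f_jf_{j-1}=f_{j-1}$. Then $f_j\ge f_{j-1}$, and (2) gives $w_j$ with
$$f_jw_j=0,\qquad w_j^*cw_j=\Phi(\pi(c))(f_j-f_{j-1})\quad(c\in E).$$
In particular $w_j\in J$. Let $f_{j+1}$ be a local unit for $C^*(E,f_j,w_j)$, and continue.

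The $f_i$ commute with one another. They satisfy
$$\begin{aligned}
f_iw_j&=w_j=w_jf_i&&(i>j),\\
f_iw_j&=0&&(i\le j),\\
w_jf_i&=0&&(i\le j-2),
\end{aligned}$$
the last because $w_j^*w_j=f_j-f_{j-1}$. As before, $w_i^*Ew_j=0$ for $i\ne j$. Put
$$v=\sum_{j=0}^Nw_j,\qquad e=\frac1N\sum_{i=0}^{N-1}f_i.$$
Then $v^*cv=\Phi(\pi(c))f_N$ and $f_Ne=e$. So $e$ and $v$ have all the required properties, except that they need not commute. However,
$$ev-ve=-\frac1N\sum_{j=0}^Nw_jg_j,$$
where $g_j$ is the sum of those $f_i$ with $i\in\{j-1,j\}$ and $0\le i<N$. As $0\le g_j\le2$,
$$\Big\|\sum_jw_jg_j\Big\|^2=\Big\|\sum_jg_j^2(f_j-f_{j-1})\Big\|\le4.$$
Thus $\|ev-ve\|\le2/N$. Since $N$ is arbitrary, (A) completes the proof. ∎

**2.** Let $D_1$ and $D_2$ be C\*-algebras with a common subalgebra $D_0$, with faithful traces agreeing on $D_0$, and with trace-preserving conditional expectations $\Phi_i:D_i\to D_0$. Put $D_i^\circ=\ker\Phi_i$. A *reduced word* is a non-empty product of elements taken alternately from $D_1^\circ$ and $D_2^\circ$. If $D_1$ and $D_2$ lie in an algebra with a trace extending the given ones, they are *free over $D_0$* when that trace vanishes on all reduced words.

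We use two properties of the reduced amalgamated free product $D_1*_{D_0}D_2$ (see Appendix 6).

(C) It is the unique C\*-algebra generated by $D_1$ and $D_2$ which has a *faithful* trace for which they are free over $D_0$.

(D) For $i=1,2$, it has a conditional expectation $\Psi_i$ onto $D_i$ which annihilates every reduced word other than those of length one from $D_i^\circ$. Hence $\Phi_1\Psi_1$ is a conditional expectation onto $D_0$ which annihilates all reduced words.

The limit trace of $B$ is usually not faithful, so (C) does not apply to free subalgebras of $B$. The next theorem shows that it takes only a conjugation invisible to the trace to repair this.

**Theorem.** *Let $D_1,D_2\subseteq B$ be separable subalgebras on each of which $\tau$ is faithful. Suppose that they have $\tau$-preserving conditional expectations onto a common nuclear subalgebra $D_0$, and are free over $D_0$. Then there is a unitary $z\in B$, commuting with $D_0$ and with $\pi(z)=1$, such that*
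$$a\mapsto a\quad(a\in D_1),\qquad b\mapsto zbz^*\quad(b\in D_2)$$
*extends to a trace-preserving embedding of $D_1*_{D_0}D_2$ in $B$.*

*Proof.* Call a pair of representations of $D_1$ and $D_2$ on one Hilbert space, agreeing on $D_0$, *tempered* if it extends to $D_1*_{D_0}D_2$. This means that it annihilates the kernel $I$ of the quotient map $x\mapsto\bar x$ from the full amalgamated free product to the reduced one. The first two steps give criteria for temperedness, valid for any $D_0,D_1,D_2$ as described before the theorem. Square brackets denote closed linear span.

First, suppose that the Hilbert space is an orthogonal sum $K=K_1\oplus K_2$ of $D_0$-invariant subspaces, with gradings $K_i=\bigoplus_{n\ge0}K_i(n)$. Suppose that, for some $d\ge1$ and all $n$,
$$D_1^\circ K_2(n)\subseteq K_1(n),\qquad D_2^\circ K_1(n)\subseteq K_2(n+d).\tag{3}$$
Let us show that the pair is tempered. Put
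$$R_1=K_1\ominus[D_1^\circ K_2],\qquad R_2=K_2\ominus[D_2^\circ K_1].$$
Since $R_1=K\ominus[D_1K_2]$, the space $R_1$ is invariant under $D_1$. Similarly, $R_2$ is invariant under $D_2$.

Let $\xi\in R_1$. A reduced word other than a single letter from $D_1^\circ$ has the form $aya'$, where $a,a'\in D_1$, and $y$ is a reduced word beginning and ending in $D_2^\circ$. We have $a'\xi,a^*\xi\in K_1$ and $yK_1\subseteq K_2$. Therefore $\langle aya'\xi,\xi\rangle=0$. By (D), linearity, and continuity,
$$\langle x\xi,\xi\rangle=\langle\Psi_1(\bar x)\xi,\xi\rangle$$
for every $x$ in the full product. Hence $I\xi=0$. The same argument applies to $\xi\in R_2$.

The vectors annihilated by the ideal $I$ thus form a closed invariant subspace containing $R_1$ and $R_2$. By (3),
$$K_2(n)\subseteq R_2+[D_2^\circ K_1(n-d)],\qquad K_1(n)\subseteq R_1+[D_1^\circ K_2(n)],$$
where $K_1(m)=0$ for $m<0$. Induction on $n$ shows that this subspace is all of $K$, as desired.

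Second, let $E$ be a C\*-algebra containing $D_1$ and $D_2$, with a conditional expectation $\Phi:E\to D_0$ extending $\Phi_1$ and $\Phi_2$. Let $\sigma$ be a representation of $E$ on a Hilbert space $H$, and let $\ell$ be an operator on $H$ with
$$\ell^*\sigma(c)\ell=\sigma(\Phi(c))\qquad(c\in E).\tag{4}$$
Then $\ell$ is an isometry. It commutes with $\sigma(D_0)$, as one sees by expanding $t^*t$ for $t=\sigma(c)\ell-\ell\sigma(c)$, $c\in D_0$. Define
$$u(\ell)=\ell(1-\ell\ell^*)+(1-\ell\ell^*)\ell^*+\ell^2\ell^{*2}.$$
This is a self-adjoint unitary. It exchanges $\ker\ell^*$ with $\ell\ker\ell^*$, and fixes the range of $\ell^2$. Write $u=u(\ell)$. We assert the following.

(i) The pair $\sigma|_{D_1}$, $u\,\sigma|_{D_2}\,u$ is tempered.

(ii) If $E=D_1*_{D_0}D_2$, with its canonical expectation $\Phi$, then the pair $\sigma|_{D_1}$, $r\,\sigma|_{D_2}\,r^*$ is tempered for every unitary $r\in C^*(u)$.

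To prove these, let $S$ be the unilateral shift on $\ell^2(\mathbb N)$. On $K=H\otimes\ell^2(\mathbb N)$, let $E$ act by $\sigma\otimes1$, and put $L=\ell\otimes S$ and $U=u(L)$. Relation (4) still holds for $L$. The character $S\mapsto1$ of $C^*(S)$ gives a homomorphism $B(H)\otimes C^*(S)\to B(H)$ which takes $L$ back to $\ell$. So it is enough to prove (i) and (ii) on $K$.

Put $K_1=\ker L^*$ and $K_2=LK$, graded by the standard basis of $\ell^2(\mathbb N)$. Both are $D_0$-invariant. By (4), and because $U=L$ on $K_1$,
$$(\ker\Phi)K_2(n)\subseteq K_1(n),\qquad UK_1(n)\subseteq K_2(n+1).\tag{5}$$
It follows that $UD_2^\circ U$ maps $K_1(n)$ into $K_2(n+2)$. So (i) follows from the first step, with $d=2$.

For (ii), apply the first step to the two algebras $E$ and $D_0\otimes\mathbb C^2$. Give $\mathbb C^2$ the uniform trace, and represent its generator $s=(1,-1)$ by $U$. The kernel of the expectation of $D_0\otimes\mathbb C^2$ onto $D_0$ is $D_0s$, so (5) gives (3) with $d=1$. We obtain a representation of
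$$G=E*_{D_0}(D_0\otimes\mathbb C^2).$$
Let $r=\lambda+\mu s$ be a unitary in $\mathbb C^2$, and expand a reduced word in $D_1$ and $rD_2r^*$. There is at most one $s$ between any two consecutive letters from $D_1^\circ$ and $D_2^\circ$. Each resulting term is therefore a scalar multiple of an alternating product of copies of $s$ and reduced words in $D_1$ and $D_2$. The latter lie in $\ker\Phi$, so each term has trace zero in $G$. Thus $D_1$ and $rD_2r^*$ are free over $D_0$ in $G$. By (C), they generate a copy of $D_1*_{D_0}D_2$. This proves (ii).

Now return to $B$, and put $E=C^*(D_1,D_2)$. The map $\pi$ is injective on each $D_i$, and the trace of $M$ is faithful. So (C) identifies $\pi(E)$ with $D_1*_{D_0}D_2$. The canonical expectation $\Phi:\pi(E)\to D_0\subseteq E$ is nuclear, because $D_0$ is. Take $e$ and $v$ from Theorem 1. With $u(v)$ defined by the same \*-polynomial as above, which is self-adjoint, put
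$$z=\exp\Big(\mathrm i\pi e\,\frac{1-u(v)}2\Big).$$
(The $\pi$ in the exponent is the number.) Since $e$ commutes with $v$, this is a unitary. Since $e\in J$, its image in $M$ is 1.

The element $e$ is central in $C^*(E,e,v)$. Let $\sigma$ be an irreducible representation of this algebra, so that $\sigma(e)$ is a scalar $t\in[0,1]$. If $t<1$, then $\sigma$ annihilates $E\cap J$, and $\sigma|_E$ factors through $D_1*_{D_0}D_2$. If $t>0$, then $\ell=\sigma(v)$ satisfies (4), for the expectation $\Phi\circ\pi$. There are thus three cases for the pair
$$\sigma|_{D_1},\qquad\sigma(z)\,\sigma|_{D_2}\,\sigma(z)^*.$$

If $t=0$, then $\sigma(z)=1$, and the pair is tempered because $\sigma|_E$ factors through the reduced product.

If $0<t<1$, then $\sigma(z)$ is a unitary in $C^*(u(\ell))$, and the pair is tempered by (ii).

If $t=1$, then $\sigma(z)=u(\ell)$, and the pair is tempered by (i).

In each case $\sigma(z)$ commutes with $\sigma(D_0)$. Irreducible representations separate points, so $z$ commutes with $D_0$, and the maps in the statement extend to a homomorphism $D_1*_{D_0}D_2\to B$. Its composition with the quotient map onto $M$ is the identification with $\pi(E)$ made above. It is therefore injective and trace-preserving. ∎

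**3.** Theorem 2 needs a supply of subalgebras that are free in trace. This is provided by Popa's independence theorem [20], in the following form.

*Let $M$ be an infinite-dimensional tracial ultraproduct of finite factors. Let $Q\subseteq M$ be an amenable von Neumann subalgebra with separable predual, and let $X\subseteq M$ be a separable subspace orthogonal to $Q$. There is a unitary $y\in Q'\cap M$ such that the trace vanishes on every non-empty product in which elements of $X$ alternate with elements of $\{y,y^*\}$.*

(It is shown in [20] that $(Q'\cap M)'\cap M=Q$, and that $Q'\cap M$ contains a diffuse abelian subalgebra free from $X$ relative to this algebra. One takes $y$ to be a Haar unitary in that subalgebra.)

**Theorem.** *Let $A$ be an infinite-dimensional unital C\*-algebra with a faithful trace $\tau$. The following conditions are equivalent.*

*(i) The trace $\tau$ determines comparison.*

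*(ii) Let $D\subseteq A$ be any separable subalgebra, and let $D_0\subseteq D$ be any nuclear subalgebra with a $\tau$-preserving conditional expectation $D\to D_0$. Then the diagonal embedding of $D$ in the norm ultrapower $A^\omega$ extends to a trace-preserving embedding of $D*_{D_0}D$, with $D$ as the first factor.*

*(iii) The pair $(A,\tau)$ is selfless.*

*Proof.* Let us first prove a statement about any ultraproduct $B$ as in Section 1.

(∗) If $D\subseteq B$ is separable, $\tau$ is faithful on $D$, and $D_0\subseteq D$ is as in (ii), then the inclusion of $D$ in $B$ extends to a trace-preserving embedding of $D*_{D_0}D$.

The algebra $Q=\pi(D_0)''$ is amenable, since $D_0$ is nuclear. The image $X$ under $\pi$ of the kernel of the expectation is orthogonal to $Q$. Let $y\in Q'\cap M$ be given by Popa's theorem, and write $y=\exp(\mathrm ik)$ with $k\in Q'\cap M$ self-adjoint.

Lift $k$ to a self-adjoint element $k_0\in B$, and let $h$ be a local unit for $C^*(D_0,k_0)$. For $c\in D_0$, the commutator of $k_0$ and $c$ lies in $J$, and so is annihilated by $1-h$. Therefore
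$$\tilde y=\exp(\mathrm i(1-h)k_0)$$
is a unitary lift of $y$ commuting with $D_0$. The algebras $D$ and $\tilde yD\tilde y^*$ are free over $D_0$, and $\tau$ is faithful on each. Theorem 2 now gives (∗).

Suppose that (i) holds, and take $B=A^\omega$. Since $A$ is infinite-dimensional and $\tau$ is faithful, $M$ is infinite-dimensional. So (ii) is a case of (∗).

Suppose that (ii) holds. If $A$ is separable, (iii) is the case $D=A$, $D_0=\mathbb C$. In general, $A*A$ is by (C) the directed union of the algebras $D*D$, with $D\subseteq A$ separable. Choose an embedding as in (ii) for each $D$, and an ultrafilter $\mathcal U$ on this directed set containing all its tails. The chosen embeddings combine into a trace-preserving embedding of $A*A$ in $(A^\omega)^{\mathcal U}$, which is diagonal on the first factor. An iterated ultrapower is an ultrapower, so (iii) holds.

The implication from (iii) to (i) is part of Theorem 3.1 of [21]. That theorem states that a selfless algebra with a trace is simple, has stable rank one, has no other normalized 2-quasitrace, and has strict comparison with respect to its trace. ∎

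In particular, the theorem applies to every II$_1$ factor, regarded as a C\*-algebra.

**4.** Selflessness is defined by means of an embedding, while condition (i) of Theorem 3 concerns only an ordered semigroup and a functional on it. For exact algebras, the semigroup alone therefore decides the matter. Call a functional on a Cuntz semigroup *non-trivial* if it takes a value in $(0,\infty)$.

**Corollary.** *A unital exact C\*-algebra $A$ is selfless with respect to some faithful trace if, and only if, $\operatorname{Cu}(A)$ is simple, is almost unperforated, is not isomorphic to $\{0,1,\dots,\infty\}$, and has exactly one non-trivial functional up to scaling.*

*Furthermore, if two separable, unital, exact, infinite-dimensional C\*-algebras have faithful traces that determine comparison, then so does their minimal tensor product.*

*Proof.* Either condition in the first assertion implies that $A$ is simple, so we may assume this. Every non-trivial functional is then finite and non-zero on $[1]$. The functionals equal to 1 on $[1]$ correspond to normalized 2-quasitraces [7], and these are traces by exactness [11]. So the last condition says that $A$ has a unique trace $\tau$, which is faithful by simplicity. For such an algebra, almost unperforation is equivalent to $\tau$ determining comparison [22].

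If $A$ is finite-dimensional, its Cuntz semigroup is $\{0,1,\dots,\infty\}$. If not, $A$ contains arbitrarily many orthogonal non-zero positive elements. Then $d_\tau$ takes arbitrarily small positive values, which no functional on $\{0,1,\dots,\infty\}$ does. A selfless algebra is infinite-dimensional, since its ultrapower contains $A*A$. The first assertion now follows from Theorem 3.

For the second assertion, both algebras are selfless by Theorem 3. Ozawa [19] proved that the minimal tensor product of separable, exact, selfless algebras is selfless. It remains to apply Theorem 3 once more. ∎

**5.** In a matrix algebra the trace determines comparison, since the Cuntz class is the rank. Theorem 2 is of interest even in this case. Let us call a separable algebra with a faithful trace *matricial* if it has a trace-preserving embedding in a norm ultraproduct of matrix algebras.

That $C^*_r(\mathbb F_2)$ is matricial was proved by Haagerup and Thorbjørnsen [12] using random matrices (see also [4]). The argument below uses only that $\mathbb F_2$ is residually finite. It does not show that random matrices converge in norm, but it does show that *every* approximation in trace can be corrected. Earlier results on amalgams include [24], where both factors are amenable groups, and [9], where the amalgamated subgroup is separable in the profinite sense.

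**Corollary.** *Let $a,b$ be the generators of $\mathbb F_2$. Let $u_n,v_n$ be unitary matrices such that the normalized trace of each non-trivial word in $u_n,v_n$ tends to zero. There are unitaries $z_n$ such that, along $\omega$, $\|z_n-1\|_2\to0$ and*
$$\|p(u_n,z_nv_nz_n^*)\|\to\|p(a,b)\|_{C^*_r(\mathbb F_2)}$$
*for every \*-polynomial $p$. In particular, $C^*_r(\mathbb F_2)$ is matricial.*

*Furthermore, if $D$ is matricial and $D_0\subseteq D$ is a nuclear subalgebra with a trace-preserving conditional expectation, then $D*_{D_0}D$ is matricial. In particular, if $C^*_r(\Gamma)$ is matricial, then so is $C^*_r(\Gamma*_\Lambda\Gamma)$ for every amenable subgroup $\Lambda\subseteq\Gamma$.*

*Proof.* Let $B$ be the ultraproduct of the matrix algebras in question. The unitaries $(u_n)$ and $(v_n)$ have Haar measure as their spectral distribution. So $M$ is infinite-dimensional, and $\tau$ is faithful on the algebra generated by either one. These two algebras are free over $\mathbb C$. Apply Theorem 2, and represent $z$ by a sequence of unitaries. Matrices $u_n,v_n$ as in the hypothesis are provided by the regular representations of finite quotients of $\mathbb F_2$.

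For the second assertion, amplify the given embedding of $D$ so that the matrix sizes tend to infinity, and apply (∗). In the case of a group, $C^*_r(\Lambda)$ is nuclear, and (C) identifies $C^*_r(\Gamma*_\Lambda\Gamma)$ with $C^*_r(\Gamma)*_{C^*_r(\Lambda)}C^*_r(\Gamma)$. ∎

**6. Appendix.** Here are the justifications of the standard facts used above.

Let $a,b\in A_+$ with $[a]\le[b]$, and let $\epsilon>0$. The module $\overline{(a-\epsilon)_+A}$ is compactly contained in $\overline{aA}$. By the description of the Cuntz order in [5], it is isomorphic to a submodule of $\overline{bA}$. The image $w$ of $(a-\epsilon)_+^{1/2}$ lies in $\overline{bA}$ and satisfies $w^*w=(a-\epsilon)_+$. This is the form of comparison used in Theorem 1.

A trace $\tau$ that determines comparison is the only trace on $A$. Indeed, let $\rho$ be another, and let $a\in A_+$. If $k\,d_\tau(a)<l$ for positive integers $k,l$, then $k[a]\le l[1]$, and so $k\,d_\rho(a)\le l$. Hence $d_\rho\le d_\tau$. Integrating this inequality for $(a-t)_+$ over $t>0$ gives $\rho\le\tau$, and so $\rho=\tau$. Consequently, in the setting of Section 1, the weak closure of each $A_n$ in its trace representation is a finite factor. By Kaplansky's density theorem, $B/J$ is the tracial ultraproduct of these factors.

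Fact (A) is Kirchberg's $\epsilon$-test ([15], Lemma 3.1), applied to norms and absolute values of traces. For (B), take an approximate unit of $S\cap J$ that is quasicentral in $S$. Its terms solve approximately any finite set of the equations
$$\tau(h)=0,\qquad hy=yh\quad(y\in S),\qquad hx=x\quad(x\in S\cap J).$$
Apply (A) to countable dense sets of $x$ and $y$. The norm estimate in (B) holds because $(1-h)y=(1-h)(y-x)$ for every $x\in S\cap J$.

Finally, $D_1*_{D_0}D_2$ is the C\*-subalgebra generated by $D_1$ and $D_2$ in the tracial von Neumann algebra amalgamated free product of their weak closures (see [3], Section 4.7, for amalgamated free products). In particular, its trace is faithful. The algebraic amalgamated product is spanned by $D_0$ and the reduced words, so freeness determines the trace on it. A faithful trace determines the norm, by
$$\|x\|=\lim_k\tau((x^*x)^k)^{1/2k}.$$
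This gives (C).

Every reduced word other than a single letter from $D_i^\circ$ is orthogonal to $D_i$. The trace-preserving expectation onto the weak closure of $D_i$ therefore annihilates these words. It thus maps the algebraic product into $D_i$, and by continuity maps $D_1*_{D_0}D_2$ into $D_i$. This gives (D).
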